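\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Oc}{\mathcal O}
\newcommand{\fg}{\mathrm{fib.gen}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Car}{Car}

\title{The exact fibering genus of very general hypersurfaces}
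\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen, Church, Ji, and Stapleton proved that very general complex Fano
hypersurfaces of dimension $n$ and degree close to $n$ have fibering genus at
least a constant times $\sqrt n$. In this paper, we compute the fibering genus
of a very general hypersurface of any degree $d\ge 300\sqrt n$. It equals
$\binom{d-2}{2}$ if the hypersurface contains a line and $\binom{d-1}{2}$ if it
does not, so projection from a line is optimal. In large dimension, this covers
all but a vanishing proportion of the Fano degrees. We specialize to a
hypersurface in characteristic $2$ which has only double points and which
carries differential forms of small degree. These forms force a fibration of low
genus to have planar fibers, and we then analyze the resulting family of planes.
\end{abstract}

\maketitle

\section{Introduction}

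This paper determines, in a wide range of degrees, the least genus of a rational
fibration in curves on a very general hypersurface $X\subset\PP^{n+1}_\CC$. This
number is the \emph{fibering genus} $\fg(X)$. The obvious fibrations are the
projections from a line $\ell$. Their fibers are plane curves of degree
$d=\deg X$, or of degree $d-1$ when $\ell\subset X$, and a general $X$ contains
a line exactly when $d\le 2n-1$. Konno \cite{Konno} showed that such projections
have minimal genus on surfaces in $\PP^3$. Related invariants were later studied
by Ein--Lazarsfeld \cite{EL} and Voisin \cite{Voisin}.

Fano hypersurfaces are covered by rational curves, so their canonical bundle
gives no lower bound. Koll\'ar \cite{Kollar} ruled out fibrations of genus $0$
for $d\ge 3\lceil (n+3)/4\rceil$ by passing to positive characteristic. Building
on this, Chen, Church, Ji, and Stapleton \cite{CCJS} proved that $\fg(X)\ge g+1$
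whenever $g\ge1$, $n\ge3$, and
\[
d\ge p\left\lceil\frac{n+\lfloor (g+5)/2\rfloor}{p+1}\right\rceil
\]
for a prime $p\ge 2g+3$. Our main result replaces this inequality with the exact
value, and it applies in much lower degrees.

\begin{Lthm}\label{thm:A}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of dimension $n\ge2$
and degree $d\ge 300\sqrt n$. Then
\[
\fg(X)=\begin{cases}
\frac12(d-2)(d-3)&\text{if } d\le 2n-1,\\[2pt]
\frac12(d-1)(d-2)&\text{if } d\ge 2n.
\end{cases}
\]
The second equality holds more generally for $d\ge\max\{2n,31\}$.
\end{Lthm}

We have not optimized the constant $300$. With this constant, the theorem
reaches the Fano range when $n$ is about $90000$. Below the threshold, the first
step of the proof still gives the leading term.

\begin{Lthm}\label{thm:B}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of dimension $n\ge9$
and degree $d$. If $b=d-2\log_2\bigl(d(n+2)\bigr)-8$ is nonnegative, then
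$\fg(X)\ge\frac12(b+1)(b+2)$.
\end{Lthm}

For large $n$, the results compare as follows.
\begin{center}
\def\arraystretch{1.3}
\begin{tabular}{c|ccc}
degree & $\log n\ll d<300\sqrt n$ & $300\sqrt n\le d<3n/4$ & $3n/4\le d\le n+1$\\
\hline
lower bound in \cite{CCJS} & none & none & $O(\sqrt n)$\\
\hline
$\fg(X)$ & $(\frac12-o(1))d^2$ & $\binom{d-2}{2}$ & $\binom{d-2}{2}$
\end{tabular}
\end{center}

\subsection{Comparison with earlier results}
Fiammengo \cite{Fiammengo} recently lowered Koll\'ar's thresholds to
$2\lceil (n+2)/3\rceil$ for ruledness and to $3\lceil (n+2)/4\rceil$ for conic
bundles. Stable irrationality is known in a far larger range. Schreieder
\cite{Schreieder} proved it in logarithmic degree, Hotchkiss \cite{Hotchkiss}
for $d\ge5$, and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} for $d=4$.
These results do not bound the fibering genus, since $\fg(Y\times\PP^1)=0$ for
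every $Y$.

Theorem~\ref{thm:A} is analogous to the theorem of \cite{BDELU} that projection
from a point computes the degree of irrationality of a very general hypersurface
of degree $d\ge 2n+1$. From that paper and \cite{BCD} we take the plan of
showing that the fibers span small linear spaces, and that these form a
congruence of order one. There the positivity comes from $K_X$. Here it comes
from a variant of Koll\'ar's differential forms.

We do not know the exact value in smaller degrees. Our argument needs a special
fiber whose singular locus contains no line, and the construction gives this
only when $d^2$ is large compared to $n$.

\begin{question}
Does the formula of Theorem~\ref{thm:A} hold for all $n\ge 2$ and all $d\ge5$?
\end{question}

\subsection{Outline of the proof}
Suppose that $d\le 2n-1$. By the specialization theorem of \cite{CCJS}, it is
enough to find one hypersurface $X_0$ in characteristic $2$ with
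$\fg(X_0)\ge\binom{d-2}2$. Its equation will be a polynomial in about $4\sqrt n$
linear and quadratic forms, with squares as coefficients. In
\S\ref{sec:forms} we show that a fibration of low genus on such a hypersurface
has planar fibers, and we deduce Theorem~\ref{thm:B}. In \S\ref{sec:model} we
construct $X_0$ and use dimension counts to restrict its plane sections. In
\S\ref{sec:main} we show that the planes either contain a fixed line of $X_0$ or
meet one special linear space in lines. We exclude the second possibility by a
further degeneration. The case $d\ge2n$ is treated over $\CC$ in
\S\ref{sec:nolines}.

\section{Background}

Throughout, $k$ is an algebraically closed field and $N=n+1$.

\begin{definition}
A \emph{fibration} of a variety $X$ over $k$ is a regular proper curve $C$ over
an intermediate field $k\subset K\subset k(X)$, with function field $k(X)$ and
with $H^0(C,\Oc_C)=K$. Its \emph{genus} is $g=\dim_KH^1(C,\Oc_C)$. The least
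such genus is $\fg(X)$.
\end{definition}

By Stein factorization, this is the definition used in \cite{CCJS}. The curve
$C$ is geometrically irreducible, but it need not be geometrically reduced. If
$X\subset\PP^N$, then $C\to\PP^N_K$ is birational onto its image. We write $H$
for the pullback of $\Oc(1)$, and call $m=\deg_KH$ the \emph{degree} of the
fibration. The fibration is \emph{planar} if the image lies in a plane of
$\PP^N_K$.

\begin{lemma}\label{lem:spec}
Let $X_0\subset\PP^N_k$ be an integral hypersurface of degree $d$ in
characteristic $2$. A very general $X\subset\PP^N_\CC$ of degree $d$ satisfies
$\fg(X)\ge\fg(X_0)$.
\end{lemma}

\begin{proof}
Lift $X_0$ to the Witt ring $W(k)$, with coefficients algebraically independent
over $\mathbb Q$. The total space is normal. By
\cite[Proposition 3.6(2)]{CCJS}, in a normal proper flat family over an
excellent DVR with geometrically integral fibers, the fibering genus of the
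geometric special fiber is at most that of the geometric generic fiber. Finally,
the fibering genus is unchanged by an extension of algebraically closed fields.
\end{proof}

\subsection{Curves over imperfect fields}
We need Castelnuovo's bound without a smoothness hypothesis.

\begin{lemma}\label{lem:cast}
A fibration of degree $m$ and genus $g$ satisfies $2g-2\le m(m-3)$. If it is not
planar, then $2g-2\le\frac12m(m-4)$.
\end{lemma}

\begin{proof}
The universal hyperplane section is a projective bundle over $C$, hence
integral. So after a purely transcendental extension of $K$, the generic
hyperplane cuts out a reduced point $\Spec E$ with $[E:K]=m$. Let $W\subset E$
be the span of $1$ and the affine coordinates. It generates $E$ as an algebra.
Since $H^0(C,\Oc_C)=K$, its dimension is that of the linear span of the image of
$C$. The sequences $0\to H^{j-1}\to H^j\to E\to0$ give
\[
g\le\sum_{j\ge1}(m-\dim W^j).
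\]
The spaces $W^j$ increase strictly until they reach $E$. This gives the first
bound.

Suppose that $\dim W\ge3$ and that $\dim W^j/W^{j-1}=1$ for some $j\ge1$.
Macaulay's growth bound, applied to the associated graded algebra, gives
$\dim W^{j+1}/W^j\le1$. Hence some $w\in W\setminus K$ satisfies
$wW^j\subset W^j$. Then $W^{j+1}/W^j$ is a vector space over $K(w)\ne K$, so it
is zero and $W^j=E$. Thus $\dim W^j\ge\min\{m,2j+1\}$ for all $j$, and
$g\le(m-2)^2/4$.
\end{proof}

Let $M$ be an $s\times s$ matrix of forms of the same degree on $\PP^2$, and let
$Z\subset\PP^2$ be a finite scheme. After trivializing $\Oc_Z(1)$, the matrix
acts on $H^0(\Oc_Z)^{s}$. We write $\rk_ZM$ for its rank over the ground field,
and we also measure lengths over the ground field. Then
\begin{equation}\label{eq:rank}
\rk_ZM=s\len Z-\len(\coker M\otimes\Oc_Z).
\end{equation}
If a curve has no component in common with $V(\det M)$, then the length of
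$\coker M$ restricted to that curve is, at each point, the intersection number
of the curve with $V(\det M)$ \cite[Lemma A.2.6]{Fulton}.

\begin{lemma}\label{lem:cond}
Let $E/k$ be a finitely generated field, and let $V(f)\subset\PP^2_E$ be an
integral curve of degree $d$. Suppose that its normalization $C$ has
$H^0(\Oc_C)=E$ and genus $g$. Let $Z$ be the conductor scheme, which has length
$\delta=\binom{d-1}2-g$.
\begin{enumerate}
\item The scheme $Z$ imposes independent conditions on forms of degree $d-3$.
For every $k$-derivation $D$ of $E$, acting on coefficients, $Df$ vanishes on
$Z$.
\item If $M$ is an $s\times s$ matrix of linear forms with $s<d$ and
$\det M\ne0$, then $\rk_ZM\ge s(\frac56\delta-\frac12d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $H^0(I_Z(d-3))=H^0(\omega_C)$ has dimension $g$, which gives the
first claim. For the second, spread $V(f)$ out to a hypersurface in a smooth
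$k$-variety. Locally, $Df$ times the Poincar\'e residue generator of the
dualizing sheaf is the restriction of a regular form. It is therefore regular on
the normalization, which means that $Df$ lies in the conductor.

(2) Resolve $V(f)$ by successively blowing up its non-regular points $P_i$. Let
$\kappa_i$ be the degree of $P_i$ over $E$, and let $E_i$ be the total transform
of its exceptional curve. Let $\mu_i\ge2$ and $\nu_i\le s$ be the multiplicities
at $P_i$ of the strict transforms of $V(f)$ and $V(\det M)$. Then
$\delta=\sum\kappa_i\binom{\mu_i}2$, and $I_Z$ is the direct image of
$\Oc(-\Theta)$, where $\Theta=\sum(\mu_i-1)E_i$.

The proximity inequalities say that $\kappa_i\mu_i\ge\sum_j\kappa_j\mu_j$, the
sum being over the points $P_j$ proximate to $P_i$. Since $\kappa_j\ge\kappa_i$
for these points, they imply $\kappa_i(\mu_i-1)\ge\sum_j\kappa_j(\mu_j-1)$. Thus
$-\Theta$ is nef over $\PP^2_E$, and hence relatively globally generated
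\cite[Theorem 12.1]{Lipman}. At a point $P\in Z$, a general local section of
$I_Z$ therefore meets $V(\det M)$ with intersection number
$\sum\kappa_i(\mu_i-1)\nu_i$, summed over the $P_i$ above $P$. It follows that
\[
\len(\coker M\otimes\Oc_Z)\le\sum_i\kappa_i(\mu_i-1)\nu_i
\le\frac12\sum_i\kappa_i\mu_i\nu_i+s\sum_i\kappa_i\Bigl(\frac{\mu_i}2-1\Bigr)
\le\frac{sd}2+\frac{s\delta}6 .
\]
The last step uses B\'ezout's theorem and the inequality
$\frac\mu2-1\le\frac16\binom\mu2$ for integers $\mu$. Now apply
\eqref{eq:rank}.
\end{proof}

\subsection{Planar fibrations}
The following is the analogue for planes of the reduction to congruences of
order one in \cite{BCD}.

\begin{lemma}\label{lem:order}
Let $X=V(F)\subset\PP^N_k$ be an integral hypersurface of degree $d$ which is
not covered by planes. Consider a fibration of degree $m>d/2$ whose image is a
curve $V(c)$ in a plane $\Pi\subset\PP^N_K$. Write $F|_\Pi=cR$. Then $K(\Pi)$ is
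a finite separable extension of $k(\PP^N)$. The two fields are equal if no
component of $V(R)$ dominates $X$.
\end{lemma}

\begin{proof}
We have $R\ne0$ and $c\nmid R$. So the map from the local ring of $\PP^N$ along
$X$ to the local ring of $\Pi$ along $V(c)$ takes a uniformizer to a
uniformizer. It is an isomorphism on residue fields. Hence $\Pi\to\PP^N_k$ is
dominant and generically \'etale.

Extend $\Pi$ to a family of planes over a normal projective model of $K$. Its
degree over $\PP^N$ is the sum, over the prime divisors dominating $X$, of the
ramification index times the residue degree. The divisor $V(c)$ contributes $1$.
A divisor that does not dominate the base is a union of planes, so it does not
dominate $X$.
\end{proof}

\section{Differential forms and lower bounds on fibering genus}\label{sec:forms}

In \S\S\ref{sec:forms}--\ref{sec:main}, the field $k$ has characteristic $2$.
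Let $S=k[x_0,\dots,x_N]$, and let $S^2$ be its subring of squares. Fix forms
$w_1,\dots,w_l\in S$, and write $w_I=\prod_{a\in I}w_a$. We consider a
hypersurface $X=V(F)$ of degree $d$ with
\[
F=\sum_{I\subset\{1,\dots,l\}}w_IG_I^2 .
\]
The ring $S^2[W_1,\dots,W_l]/(W_a^2-w_a^2)$ is free over $S^2$ on the monomials
$W_I$, and it carries the derivations $\partial_a=\partial/\partial W_a$. Put
$\Phi=\sum W_IG_I^2$ and $F_a=(\partial_a\Phi)(w)$. Then $dF=\sum F_a\,dw_a$.

\begin{proposition}\label{prop:forms}
Assume the following.
\begin{enumerate}
\item[(a)] The hypersurface $X$ is integral, and the covectors $dw_a$ on
$\mathbb A^{N+1}$ are independent at a general point of the affine cone
$\hat X$.
\item[(b)] The coefficients of the elements $\Phi\,\partial_a\Phi$, for
$1\le a\le l$, have no common zero in $\PP^N$.
\item[(c)] The number $b=d-\sum\deg w_a-3-2\log_2d$ is nonnegative.
\end{enumerate}
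Then every fibration of $X$ of degree $m$ and genus $g\le d^2/2$ satisfies
$2g-2\ge bm$. Consequently $m\ge b+3$ and $g\ge\frac12(b+1)(b+2)$. If the
fibration is not planar, then $g\ge(b+1)^2$.
\end{proposition}

The form used below is modeled on Koll\'ar's \cite{Kollar}. We control its poles
with the Cartier operator $\Car$, a tool also applied to extension problems in
\cite{Kawakami}. Inseparable quotients, which we use to handle non-smooth
fibers, appear in related roles in \cite{CCJS,Fiammengo}.

\begin{proof}
\emph{Step 1: a regular form.} On $\hat X$ the only relation among the $dw_a$ is
$\sum F_a\,dw_a=0$. So
\[
\omega=F_a^{-1}\,dw_1\wedge\dots\wedge\widehat{dw_a}\wedge\dots\wedge dw_l
\]
is a nonzero rational form, independent of the index $a$ with $F_a|_X\ne0$. We
claim that $\omega$ is regular along every divisorial valuation $v$ centered on
$\hat X\setminus\{0\}$. This is clear if some $F_a$ is a unit, so suppose that
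$v(F_a)>0$ for all $a$.

By (b), there are $a$ and $I$ such that the coefficient $\gamma^2$ of $W_I$ in
$\Phi\,\partial_a\Phi$ is a unit at $v$. Put $U=W_{I^c}\,\partial_a\Phi$ and
$u=U(w)$. Then $v(u)>0$, and $\gamma^2$ is the coefficient of $W_1\cdots W_l$ in
$U\Phi$. If, say, $F_1|_X\neq0$, then
\[
u\omega=F_1^{-2}\,\bigl(\partial_1(U\Phi)\bigr)(w)\;dw_2\wedge\dots\wedge dw_l .
\]
This form is closed, and all of its terms are exact except the one involving
$w_2\cdots w_l$. Hence $\Car(u\omega)=\gamma\omega$.

Choose a $2$-basis $(t_i)$ of $k(\hat X)$ consisting of a uniformizer and of
lifts of a $2$-basis of the residue field. Any form can be written as
$\eta=\sum_{I,J}c_{IJ}^2\,t_I\,(d\log t)_J$. Its order in the logarithmic frame
$(d\log t)_J$ is $v(\eta)=\min v(c_{IJ}^2t_I)$. For closed $\eta$ we have
$\Car(\eta)=\sum_Jc_{\emptyset J}(d\log t)_J$, so $2v(\Car\eta)\ge v(\eta)$.
Therefore $2v(\omega)\ge v(u)+v(\omega)$, that is, $v(\omega)\ge v(u)>0$. This
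proves the claim.

\emph{Step 2: a positive subsheaf.} Put $\alpha=d-\sum\deg w_a$, so that
$\omega$ has weight $-\alpha$. Let $C/K$ be the fibration. Pull back the
$\mathbb G_m$-torsor $\hat X\setminus\{0\}\to X$ to $C$. Its one-forms of weight
zero form an extension
\[
0\to\Omega_{C/k}\to\mathcal P\to\Oc_C\to0 .
\]
Let $\mathcal A'\subset\mathcal P$ be the saturated subsheaf of rank $l-1$
generically spanned by the forms $dw_a/x_0^{\deg w_a}$. By Step 1, $\omega$ is a
section of $\det\mathcal A'\otimes H^{-\alpha}$. Put
$\mathcal A=\mathcal A'\cap\Omega_{C/k}$. Since
$\mathcal A'/\mathcal A\subset\Oc_C$, we get $\deg\mathcal A\ge\alpha m$.

Write $\varphi_a=w_a/x_0^{\deg w_a}$. Then $\mathcal A$ is generically spanned
by exact forms. These are the $d\varphi_a$ for $w_a$ of even degree, and the
$d(\varphi_a\varphi_{a'})$ for $w_a,w_{a'}$ of odd degree. Let
$\mathcal B\subset\Omega_{C/k}$ be the saturation of the sum of $\mathcal A$ and
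the image of $\Omega_{K/k}\otimes\Oc_C$. The quotient $\mathcal B/\mathcal A$ is
generically generated by global sections, so $\deg\mathcal B\ge\alpha m$. Let
$\mathcal G=(\Omega_{C/k}/\mathcal B)^\vee$, and let $r$ be its rank. Since
$\det\Omega_{C/k}\cong\omega_{C/K}$, we have
\begin{equation}\label{eq:G}
2g-2\ge\alpha m-\deg\mathcal G .
\end{equation}

\emph{Step 3: bounding $\deg\mathcal G$.} Because $\mathcal B$ is generically
spanned by exact forms, $\mathcal G$ is the foliation of a purely inseparable
$K$-morphism $\pi\colon C\to C'$ of height at most one and degree $2^r$, with
$C'$ regular. The field $K(C')$ contains the square of a nonconstant affine
coordinate, so $2^r\le2m$. The canonical bundle formula for such quotients
\cite{Ekedahl} reads $\pi^*\omega_{C'}\cong\omega_C\otimes(\det\mathcal G)^{-1}$
in characteristic $2$. As $\deg\omega_{C'}\ge-2$, it gives
$\deg\mathcal G\le2g-2+4m$. With \eqref{eq:G}, we obtain $4g-4\ge(\alpha-4)m$.
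Since $\alpha\ge5$, it follows that $m\le2d^2$, and so $r+1\le3+2\log_2d$.

On the other hand, $\Omega^r_{\PP^N}(r+1)$ is globally generated. So
$(\det\mathcal G)^{-1}\otimes H^{r+1}$ has a nonzero section, and
$\deg\mathcal G\le(r+1)m$. Now \eqref{eq:G} gives $2g-2\ge bm$. The remaining
assertions follow from Lemma~\ref{lem:cast}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $r=\lceil\log_2(n+2)\rceil+1$ and $l=2r+1\le n+2$. Let $w_1,\dots,w_l$ be
distinct coordinates. As in \cite{Schreieder}, we use the fact that a few
variables have many squarefree monomials. Take
\[
F=\sum_Iw_IA_I^2+w_l\sum_Jw_JB_J^2 ,
\]
where $I\subset\{1,\dots,r\}$ has $|I|\equiv d$ and $J\subset\{r+1,\dots,2r\}$
has $|J|\equiv d-1$ modulo $2$. The $A_I$ and $B_J$ are general forms of the
appropriate degrees.

Each of these two collections has $2^{r-1}>N$ members, so it has no common zero.
The products $A_I^2B_J^2$ are coefficients of $\Phi\,\partial_l\Phi$, which
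gives (b). At a point with $w_1\ne0$, the $1$-jets of $w_1,\dots,w_r$ are
independent, and so are those of $1,w_1w_2,\dots,w_1w_r$. By symmetry, a
singularity at a given point outside $V(w_1,\dots,w_r)$ imposes at least $r$
conditions on the $A_I$. So $\Sing V(F)$ has codimension at least $r\ge3$ in
$\PP^N$, which gives (a). Since $l\le2\log_2(n+2)+5$, the theorem follows from
Proposition~\ref{prop:forms} and Lemma~\ref{lem:spec}.
\end{proof}

\section{A degeneration with only double points}\label{sec:model}

In this section and the next, we assume that $300\sqrt n\le d\le2n-1$. In
particular, $\sqrt n>150$. Put $s=\lceil2\sqrt n\rceil+3$, and write $d=2e+1$ or
$d=2e+2$. Then
\begin{equation}\label{eq:num}
s\ge300,\qquad 4s\le n,\qquad s^2\ge4n,\qquad\binom{s-2}2>2n+6,\qquad d-1\ge147s .
\end{equation}

\begin{construction}\label{con}
Let $z_i=x_i$ for $1\le i\le s$, and let $\Lambda=V(z_1,\dots,z_s)$. Let
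$q_1,\dots,q_s$ be quadratic forms. Define $X_0=V(F)\subset\PP^N_k$, of degree
$d$, by
\[
F=\begin{cases}
\sum_iz_iA_i^2+\sum_{i,j}z_iq_jB_{ij}^2&\text{if $d$ is odd},\\[3pt]
A^2+\sum_{i<j}z_iz_jA_{ij}^2+\sum_jq_jB_j^2&\text{if $d$ is even}.
\end{cases}
\]
All the forms $q_\bullet,A_\bullet,B_\bullet$ are \emph{generic}, meaning that
their coefficients are algebraically independent over $\FF_2$. The forms
$A_i,A_{ij},B_j$ have degree $e$. We regard $(A_{ij})$ as an alternating matrix.
We use the notation of \S\ref{sec:forms} with $(w_1,\dots,w_{2s})=(z,q)$.
\end{construction}

Points, lines, and curves in this section may be defined over any algebraically
closed extension of $k$.

\begin{lemma}\label{lem:gen}
The following hold.
\begin{enumerate}
\item Modulo $dz_1,\dots,dz_s$, the covectors $dq_j$ have rank $s$ away from a
set of codimension at least $2$, and rank at least $s-1$ at every point of
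$\PP^N$.
\item At every point, $(B_{ij})$ has rank at least $2$ if $d$ is odd, and
$(A_{ij})$ has rank at least $4$ if $d$ is even.
\item Let $d$ be even. On any parametrized line, write
$(A_{ij})=\sum_r\Gamma_r\,y_1^ry_2^{e-r}$. Every nontrivial linear combination
of $\Gamma_1,\Gamma_3,\Gamma_5$ has rank at least $4$.
\item The locus $\Sing X_0$ has codimension at least $s-1$ in $\PP^N$ and
contains no line. Each of its points has multiplicity $2$ on $X_0$.
\item On a plane not contained in $\Lambda$, the form $F$ is not divisible by
the $(d-2)$-nd power of a linear form. In particular, it is nonzero.
\item The hypotheses of Proposition~\ref{prop:forms} hold, with $b\ge0.9d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At a fixed point, $dq_j$ can be any covector that kills the Euler vector.
Modulo the $dz_i$, these covectors form a space of dimension at least $N-s$. So
corank at least $r$ imposes at least $r(N-2s+r)$ conditions. This exceeds $1$
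for $r=1$ and exceeds $N$ for $r=2$.

(2), (3) Square matrices of rank at most $1$ have codimension $(s-1)^2$.
Alternating matrices of rank at most $2$ have codimension $\binom{s-2}2$. Points
depend on $N$ parameters. A parametrized line together with a point of $\PP^2$
depends on at most $2n+6$ parameters. Now use \eqref{eq:num}.

(4) By (1), the vanishing of $dF$ at a given point imposes at least $s-1$
conditions on the values of the $A_i$ if $d$ is odd, or of the $B_j$ if $d$ is
even. These values are independent at $e+1$ points of a line, and
$(s-1)(e+1)>2n$. This proves the first two claims.

Put $F_{ab}=(\partial_a\partial_b\Phi)(w)$. By (2), the alternating matrix
$(F_{ab})$ has rank at least $4$ everywhere. The Hessian of $F$ is the
alternating form
\[
\sum_{a<b}F_{ab}\,dw_a\wedge dw_b+\sum_jF_{s+j}\,\mathrm{Hess}(q_j).
\]
The first sum vanishes on the vector space underlying $\Lambda$, where the forms
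$\mathrm{Hess}(q_j)$ remain independent. So if the Hessian vanishes at a point,
both sums vanish there. But the first sum is nonzero, since $(F_{ab})$ has rank
at least $4$ and the $dw_a$ satisfy at most one relation. Thus there is no point
of multiplicity at least $3$.

(5) The restrictions of $F$ to a fixed such plane fill a linear space of
dimension at least $\binom{e+2}2$. The excluded forms lie in a variety of
dimension at most $8$, and $\binom{e+2}2-8>3N$.

(6) Condition (a) follows from (1) and (4). Regard the quadratic part $\Phi_2$
of $\Phi$ as a bivector. The cubic part of $\Phi\,\partial_a\Phi$ is
$\Phi_2\wedge\partial_a\Phi_2$. Since $\Phi_2$ has rank at least $4$ at every
point, this is nonzero there for some $a$. This gives (b). Finally,
$b=d-3s-3-2\log_2d\ge0.9d$ by \eqref{eq:num}.
\end{proof}

\subsection{Curves of low gonality}
The next lemma uses the method of Riedl--Yang \cite{RY} of passing to linear
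sections. They applied it to rational curves in spaces of lines over $\CC$.

\begin{lemma}\label{lem:hyp}
The following hold.
\begin{enumerate}
\item The Fano scheme of lines on a generic hypersurface in $\PP^N$ of degree at
least $5s$ contains no rational curve.
\item No rational curve in the Fano scheme of $X_0$ passes through a line
$\ell$, unless $d$ is odd and $\ell\subset\Lambda$.
\item Let $d$ be odd, and put $T=V(A_1,\dots,A_s)$. Then $T$ contains no curve
of gonality at most $s$, and $T$ meets every plane in a scheme of length less
than $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We estimate codimensions over an uncountable field. By Smith
\cite[Theorem 1.4]{Smith}, in any characteristic a very general hypersurface of
degree $r$ in $\PP^s$ has covering gonality at least $(r-s+2)/2$, even when
inseparable covering families are allowed. So for each $r\ge3s$ there is a form
$P_r$ of degree $r$ on $\PP^s$ such that $[1:0:\dots:0]$ lies on $V(P_r)$, but
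on no curve in $V(P_r)$ of gonality at most $s$.

We use the following observation. Let $\theta$ be a morphism from
$\Hom(k^j,k^{s^2})$ to a vector space, with $j\le s^2$ and $\theta(0)=0$. A
closed cone that contains $\theta(\beta)$ for no injective $\beta$ has
codimension greater than $s^2-j$. Indeed, the preimage of each component is
nonempty, so its codimension is at most that of the component. The preimage lies
in the set of non-injective maps, which has codimension $s^2-j+1$.

Call a pair (equations, line) or (equations, point) \emph{bad} if a curve of the
excluded kind passes through the line or the point. Every component of a limit
of curves of gonality at most $j$ has gonality at most $j$. To see this,
restrict a valuation of the component to a rational subfield of index at most
$j$. The residue field of the restriction is rational, and gonality does not
increase under dominant maps \cite[Proposition A.1(vii)]{Poonen}. Hence the bad
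pairs form a countable union of closed sets defined over $\FF_2$, which we may
take to be stable under scaling the equations. It suffices to show that the bad
equations have codimension greater than $2n$ for a fixed line, and greater than
$N$ for a fixed point.

(1) Let the degree be $r\ge5s$. Using blocks $\xi_0,\dots,\xi_{s-1}$ of $s$
variables each, put
\[
G(y_1,y_2,\xi)=\sum_{i=0}^{s-1}(y_1y_2)^i\,P_{r-2i}(y_1+y_2,\xi_i).
\]
Consider a rational family of lines $\xi_i=a_iy_1+b_iy_2$ in $V(G)$ that passes
through the line $\xi=0$. Setting $y_2=0$ or $y_1=0$ gives
$P_r(1,a_0)=P_r(1,b_0)=0$. So $a_0=b_0=0$ identically, and the first summand
vanishes. Dividing by $y_1y_2$ and repeating, we see that the family is
constant. Now take coordinates $(y_1,y_2,x')$ on $\PP^N$ in which the fixed line
is $x'=0$. Apply the observation to $\theta(\beta)=G(y_1,y_2,\beta x')$. It
gives codimension greater than $s^2-n>2n$.

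(2) Fix the $q_j$. If $d$ is even, take $A=\theta(\beta)$. If $d$ is odd, choose
$i$ with $z_i|_\ell\ne0$ and take $A_i=\theta(\beta)$. Set the other forms
$A_\bullet,B_\bullet$ equal to zero. The argument of (1) applies.

(3) Let the fixed point be $[1:0]$ in coordinates $(x_0,x')$. Apply the
observation to $A_i=P_e(x_0,\beta_ix')$, where $\beta_1,\dots,\beta_s$ are the
blocks of $\beta$. It gives codimension greater than $s^2-N>N$. Finally, a
planar scheme of length $s$ imposes $s^2$ conditions on the $A_i$. Such schemes
depend on at most $3(N-2)+2s<s^2$ parameters.
\end{proof}

\subsection{Moving plane sections}
Our last dimension count limits the schemes on which $s$ infinitesimal
deformations of a plane section can all vanish. It works because $dF$ involves
only the $2s$ forms $dw_a$, so these deformations depend on few parameters.

\begin{lemma}\label{lem:count}
Let $\iota\colon\mathbb A^3\to\mathbb A^{N+1}$ be an injective linear map. For
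$1\le j\le s$ and $1\le a\le2s$, let $\eta_{ja}$ be a ternary form of degree
$\deg w_a$. Let $Z\subset\PP^2$ be a scheme of length $\lambda\ge d-1$ that
imposes independent conditions on forms of degree $d-2$. Suppose that
\begin{equation}\label{eq:van}
\sum_a\eta_{ja}\,\iota^*F_a\quad\text{vanishes on $Z$ for } j=1,\dots,s .
\end{equation}
Put $M=(\eta_{ji})_{1\le j,i\le s}$. Let $\zeta=1$ if $d$ is odd, and let
$\zeta$ be any linear combination of the $z_i$ if $d$ is even. Then
$\rk_Z(\iota^*\zeta\cdot M)<0.31\,s\lambda$.
\end{lemma}

\begin{proof}
Write $\rho$ for this rank. For fixed $q_j$ and fixed data $(\iota,\eta,Z)$, the
conditions \eqref{eq:van} are linear in the squares of the coefficients of
$A_\bullet,B_\bullet$. We bound their number from below by evaluating them on
the equations $\zeta\sum_iz_i\gamma_i^2$ with $\deg\gamma_i=e$. These have the
shape prescribed in Construction~\ref{con}.

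On such an equation, the forms in \eqref{eq:van} are obtained by applying a
matrix $M'$ to the vector $(\iota^*\gamma_i^2)$. If $d$ is odd, then $M'=M$. If
$d$ is even and $\zeta=\sum\epsilon_iz_i$, then
$F_i=\zeta\gamma_i^2+\epsilon_i\sum_hz_h\gamma_h^2$. So $M'$ differs from
$\iota^*\zeta\cdot M$ by a column times a row. In both cases
$\rk_ZM'\ge\rho-\lambda$.

Choose affine coordinates $x,y$ on a chart containing $Z$. Let
$U\subset H^0(\Oc_Z)$ be the space of squares of polynomials of degree at most
$e$. Since $2e\ge d-2$, we have $H^0(\Oc_Z)=U+xU+yU+xyU$. As $M'$ is
$\Oc_Z$-linear, it follows that $\dim M'(U^s)\ge\frac14(\rho-\lambda)$.

The map $\iota$ depends on $3(N+1)\le s^2$ parameters, the forms $\eta_{ja}$ on
$9s^2$, and the scheme $Z$ on $2\lambda$. Since $F$ is generic, we must have
$\frac14(\rho-\lambda)\le10s^2+2\lambda$. By \eqref{eq:num},
\[
\rho\le40s^2+9\lambda\le\Bigl(\frac{40}{147}+\frac9{300}\Bigr)s\lambda<0.31\,s\lambda .\qedhere
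\]
\end{proof}

\section{The fibering genus of hypersurfaces containing a line}\label{sec:main}

This section proves the following result, which gives the first case of
Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:X0}
The hypersurface of Construction~\ref{con} satisfies
$\fg(X_0)\ge\binom{d-2}2$.
\end{theorem}

All generic choices of the forms are conjugate, so we may make a convenient one.
Let $k_0$ be an uncountable algebraically closed field of characteristic $2$,
and let $k=\overline{k_0(\tau)}$. Take $q_j,A_i,A_{ij}$ over $k_0$, and put
\begin{equation}\label{eq:tau}
B_\bullet=\tau B'_\bullet,\qquad A=a^2b+\tau A',\qquad\deg a=5s .
\end{equation}
Here $a$ and $b$ are forms, $\deg b\ge5s$, and the forms
$q_j,A_i,A_{ij},B'_\bullet,A',a,b$ are jointly generic with coefficients in
$k_0$. The resulting $q_\bullet,A_\bullet,B_\bullet$ are generic. The parameter
$\tau$ plays no role until \S\ref{sec:odd}.

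For the rest of the proof, suppose that $X_0$ has a fibration $C/K$ of genus
$g<\binom{d-2}2$.

\subsection{Reduction to vertical planes}
By Proposition~\ref{prop:forms} and Lemma~\ref{lem:gen}(6), the fibration is
planar, of degree $m\ge0.9d$. Write $F|_\Pi=cR$ as in Lemma~\ref{lem:order},
which applies by Lemma~\ref{lem:gen}(5).

Let $E$ be the function field of the affine cone over $\Pi$, and let
$p=(p_0,\dots,p_N)$ be the tautological $E$-point of that cone. Then $E$ is
finite and separable over the rational function field $L=k(p_0,\dots,p_N)$. So
the derivations $D_j=\partial/\partial p_j$ extend to $E$. Also, $E$ is purely
transcendental over $K$. Hence $C_E$ is regular of genus $g$, and $c$ stays
irreducible over $E$. Parametrize $\Pi_E$ by
\[
\iota(t,y_1,y_2)=tp+y_1v_1+y_2v_2,\qquad v_1,v_2\in E^{N+1},
\]
and put $f=\iota^*F$ and $\eta_{ja}=D_j(\iota^*w_a)$. Derivations kill squares,
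so
\[
D_jf=\sum_a\eta_{ja}\,\iota^*F_a .
\]
The matrix $M=(\eta_{ji})_{1\le j,i\le s}$ is the identity at $(1,0,0)$, so
$\det M\ne0$. We call $\Pi$ \emph{vertical} if it meets $\Lambda$ in a line.
Equivalently, the linear forms $\iota^*z_i$ are all proportional.

\begin{lemma}\label{lem:R}
Up to a scalar, $R$ is a product of at most two linear forms over $K$. If $R$ is
constant, then $d$ is even and $\Pi$ is vertical.
\end{lemma}

\begin{proof}
For any finite scheme $Z$ and any $\zeta$ as in Lemma~\ref{lem:count}, we have
\begin{equation}\label{eq:zeta}
\rk_Z(\iota^*\zeta\cdot M)\ge\rk_ZM-s\len\bigl(Z\cap V(\iota^*\zeta)\bigr).
\end{equation}

Suppose that $r=\deg R\ge2$. Take $Z=V(c,R)$, of length $\lambda=rm\ge d-1$.
This complete intersection imposes independent conditions in degree $r+m-2=d-2$.
Each $D_jf$ vanishes on it by the Leibniz rule. Since $m>s$, the restriction of
$\coker M$ to $V(c)$ has length $sm$. Hence $\rk_ZM\ge s(r-1)m$.

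Take $\zeta=1$ or $\zeta=z_1$, according to the parity of $d$. The length in
\eqref{eq:zeta} is at most $m$. If $r\ge3$, the rank is at least
$s(r-2)m\ge s\lambda/3$, contradicting Lemma~\ref{lem:count}. If $r=2$ and $R$
is irreducible over $K$, the length is at most $2$. The rank is then at least
$s(m-2)\ge s\lambda/3$, which is again a contradiction. This proves the first
claim.

Now suppose that $R$ is constant. Let $Z$ be the conductor scheme of $V(f)$. Its
length is $\lambda=\binom{d-1}2-g\ge d-1$. If $d$ is odd, take $\zeta=1$. If $d$
is even and $\Pi$ is not vertical, take $\zeta$ general. In the latter case the
lines $V(\iota^*\zeta)$ have at most one base point. A general one meets $Z$ in
length $\nu$, where $\nu$ is the order of $I_Z$ at that point, and
$\binom{\nu+1}2\le\lambda$. In both cases, Lemma~\ref{lem:cond} and
\eqref{eq:zeta} give
\[
\rk_Z(\iota^*\zeta\cdot M)\ge s\Bigl(\frac56\lambda-\frac{\lambda+1}2-\sqrt{2\lambda}\Bigr)>0.32\,s\lambda ,
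\]
because $\lambda\ge147s\ge44100$. This contradicts Lemma~\ref{lem:count}.
\end{proof}

\begin{lemma}\label{lem:EL}
We have $E=L$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:order}, it suffices to show that no line in $V(R)$ dominates
$X_0$. Suppose that one does. Let $Y$ be a model of $K$, so $\dim Y=n-1$. The
line defines a rational map from $Y$ to the Fano scheme of $X_0$. It is
generically finite onto its image, since these lines cover $X_0$.

By Lemma~\ref{lem:hyp}(2), the composite map from $X_0$ to the Fano scheme
contracts a general line of the covering family. Hence $X_0\dashrightarrow Y$
contracts it as well. The general fiber of $X_0\dashrightarrow Y$ is
irreducible, so it is supported on a line. Thus $c$ is geometrically the $m$-th
power of a linear form. Since $m\ge d-2$, this contradicts
Lemma~\ref{lem:gen}(5).
\end{proof}

\begin{lemma}\label{lem:const}
The plane $\Pi$ contains no line $\ell\subset X_0$ defined over $k$.
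\end{lemma}

\begin{proof}
Otherwise, choose $v_1,v_2\in k^{N+1}$ spanning $\ell$, and write $f=tc'$. Then
$D_jc'=\iota^*(\partial F/\partial x_j)$ for $0\le j\le N$. So every non-regular
point of $V(c')$ maps into $\Sing X_0$. By Lemma~\ref{lem:gen}(4), the generic
plane through $\ell$ meets $\Sing X_0$ only in the finite set
$\ell\cap\Sing X_0$. Each point of this set is a double point of $X_0$ defined
over $k$. Since $p$ is generic, $f$ has multiplicity $2$ there, and $c'$ has
multiplicity $1$.

Thus $V(c')$ is a regular plane curve of degree $d-1$. It is then integral and
equal to $C_L$. So $g=\binom{d-2}2$, contrary to our assumption.
\end{proof}

Since $L/k$ is purely transcendental, Lemma~\ref{lem:hyp}(2) shows that an
$L$-line in $X_0$ is defined over $k$, unless $d$ is odd and the line lies in
$\Lambda$. Therefore only two cases remain:
\begin{enumerate}
\item[(i)] $d$ is odd and $\Pi$ is vertical;
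\item[(ii)] $d$ is even, $\Pi$ is vertical, and $f$ is irreducible.
\end{enumerate}

To exclude them, we let $\tau$ tend to $0$. The plane $\Pi_L$, the curve $C_L$,
and the map between them descend to $k'(p)$ for some finite extension $k'$ of
$k_0(\tau)$. The descended curve is regular of genus $g$. Extend the $\tau$-adic
valuation to $k'$, and let $\Oc\subset k'(p)$ be the ring of its Gauss
extension. This is an excellent DVR with residue field $L_0=k_0(p)$, and it is
preserved by the $D_j$.

Choose $v_1,v_2\in\Oc^{N+1}$ spanning $\Pi\cap\Lambda$, with independent
reductions. Then $\iota^*z_i=p_it$, and the reduction $\bar\iota$ parametrizes a
plane over $L_0$.

\subsection{Vertical planes in odd degree}\label{sec:odd}
In case (i), we have $f=tc'$, where
\[
c'=\sum_ip_i\,\iota^*(A_i^2+\tau^2G_i),\qquad G_i=\sum_jq_j(B'_{ij})^2 .
\]
As in Lemma~\ref{lem:const}, we get a contradiction if $V(c')$ is regular. So
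suppose that it has a non-regular point. The forms $D_jc'$ and
$\tau^{-2}\,\partial c'/\partial t$ vanish there. Specializing this point gives
a geometric point $P$ of the reduced plane such that
\begin{equation}\label{eq:polar}
A_1(P)=\dots=A_s(P)=0,\qquad
\sum_{i=1}^s\sum_{h=0}^Np_ip_h\,\frac{\partial G_i}{\partial x_h}(P)=0 .
\end{equation}

By Lemma~\ref{lem:hyp}(3), the point $P\in T$ has degree less than $s$ over
$L_0$. It defines a rational map to $T$ from a cover of $\mathbb A^{N+1}_{k_0}$
of that degree. If this map were nonconstant, its restriction over a general
line would give a curve of gonality less than $s$ in $T$. Hence $P$ is defined
over $k_0$.

The last equation in \eqref{eq:polar} is then an identity of polynomials in $p$.
It shows that each $dG_i(P)=\sum_jB'_{ij}(P)^2\,dq_j(P)$ lies in the span of
$dz_1,\dots,dz_s$. By Lemma~\ref{lem:gen}(2), this gives two independent
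relations among the $dq_j(P)$ modulo the $dz_i$. This contradicts
Lemma~\ref{lem:gen}(1), so case (i) does not occur.

\subsection{Vertical planes in even degree}
In case (ii), write $\bar\iota^*(a^2b)=\gamma(y_1,y_2)+t\gamma'$. The reduction
of $f$ is
\[
\bar f=\gamma^2+t^2U,\qquad U=(\gamma')^2+\sum_{i<j}p_ip_j\,\bar\iota^*A_{ij}^2 .
\]
The form $U$ has degree $d-2$ and involves only even powers of $t,y_1,y_2$.

We first show that the forms $D_jU=\sum_ip_i\,\bar\iota^*A_{ij}^2$, for
$1\le j\le s$, have no common zero. Suppose that $P$ is one, with residue field
$L'$. Differentiating gives $\sum_iA_{ij}(P)^2\,dp_i=0$ in $\Omega_{L'/k_0}$ for
all $j$. The map $\Omega_{L_0/k_0}\otimes L'\to\Omega_{L'/k_0}$ is between
spaces of equal dimension. Its cokernel has dimension at most $2$, since $L'$ is
generated by two elements over $L_0$. So the $dp_i$ satisfy at most two
independent relations, contradicting Lemma~\ref{lem:gen}(2). It follows that
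both $V(U)$ and the finite scheme $V(t,U)$ are regular.

Let $\mathcal Y$ be the normalization of $V(f)\subset\PP^2_\Oc$, and let $Y$ be
its special fiber. Then $Y$ is connected, it has no embedded points, and
$\chi(\Oc_Y)=1-g$.

\begin{lemma}
We have $\gamma=0$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\ne0$. Since $D_j\bar f=t^2D_jU$, the curve $V(\bar f)$ is
regular away from the finite set $V(t,\gamma)$. So it is reduced, and $Y$ is a
partial normalization of it. Writing $\delta$ for the colength of the structure
sheaf in its normalization, we get
\[
\delta(V(\bar f))\ge\binom{d-1}2-g\ge d-1 .
\]

On the affine charts $y_i\ne0$, the equations $\gamma=t\theta$ and $\theta^2=U$
define another partial normalization $Y'$. The module
$\Oc_{Y'}/\Oc_{V(\bar f)}$ is generated by $\theta$ and killed by $t$ and
$\gamma$. So it has length at most $\deg\gamma=e+1$. Applying
$\partial/\partial t$ and the $D_j$ to the two equations shows that $Y'$ is
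regular except where $t=\theta=0$.

At such a point, $t$ and $\theta$ are regular parameters on the surface
$\theta^2=U$. Since $V(t,U)$ is reduced, $\gamma$ is locally a multiple of
$U|_{t=0}$. Moreover $U|_{t=0}\equiv U$ modulo $t^2$. So $Y'$ has an equation
$t\theta+\alpha\theta^2+\beta t^2=0$. This is a node, and it contributes the
degree of the point to $\delta(Y')$. These points are zeros of $ab$ on the line
$t=0$, so their total degree is at most $e+1-\deg a$. Altogether
$\delta(V(\bar f))\le d-\deg a<d-1$, a contradiction.
\end{proof}

The line $\ell=V(t)$ of the reduced plane therefore lies in $V(a)$ or in $V(b)$.
By Lemma~\ref{lem:hyp}(1), it is defined over $k_0$. We may assume that
$\bar v_1,\bar v_2$ are defined over $k_0$ as well. We now have $\bar f=t^2U$.

\begin{lemma}\label{lem:field}
The scheme $V(t,U)$ is the spectrum of a field $L_1$ of degree $d-2$ over $L_0$.
This field contains no quadratic extension of $L_0$.
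\end{lemma}

\begin{proof}
The form $\gamma'|_{t=0}$ is linear in $p$. So
\[
U|_{t=0}=\sum_{r=0}^eQ_r(p)\,y_1^{2r}y_2^{2e-2r},
\]
where the $Q_r$ are quadratic forms over $k_0$. The alternating matrix of $Q_r$
is obtained by squaring the entries of the matrix $\Gamma_r$ of
Lemma~\ref{lem:gen}(3). By Lemma~\ref{lem:gen}(2), at each $k_0$-point of $\ell$
the form $U|_{t=0}$ is an irreducible quadric in $p$. Hence it is irreducible in
$k_0[p,y_1,y_2]$, and so over $L_0$. Thus $L_1=L_0[y]/(P(y^2))$ is a field,
where $P(u)=\sum Q_ru^r$.

Suppose that $L_1$ contains an inseparable extension $L_0(\sqrt\beta)$. Then
$P(y^2)/Q_e$ is the square of the minimal polynomial of $y$ over that field. So
every $Q_r$ lies in $Q_e(L_0^2+\beta L_0^2)$. However, $1$ and the $p_ip_j$ with
$i<j$ are linearly independent over $L_0^2$. By Lemma~\ref{lem:gen}(3), so are
$Q_1,Q_3,Q_5$. This is a contradiction.

A separable quadratic subextension would lie in $L_0[u]/(P)$. The ratios
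$Q_r/Q_e$ lie in $k_0(\PP^N)$, over which $L_0$ is purely transcendental. So the
subextension comes from a quadratic extension of $k_0(\PP^N)$, with involution
$\sigma$, over which $P$ is proportional to a product $P_1P_1^\sigma$. By purity
and the simple connectedness of $\PP^N$, this extension ramifies along a prime
divisor. There $\sigma$ fixes the valuation and acts trivially on the residue
field. Scaling $P_1$ to be primitive, we see that $P$ reduces to a scalar
multiple of the square $\bar P_1^2$. Hence $Q_1$ and $Q_3$ both vanish on the
divisor. But they are irreducible and not proportional, by
Lemma~\ref{lem:gen}(3).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:X0}]
The fiber $Y$ has a component $Y_1$ of multiplicity one that is finite and
birational over the regular curve $V(U)$. So $Y_1\cong V(U)$. The other
components lie over $\ell$, with degree at most $2$. As $Y$ is connected, one of
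them meets $Y_1$. Call it $Y_2$, and give it the reduced structure.

The scheme $Y_1\cap Y_2$ is a nonempty closed subscheme of $V(t,U)$, so it
equals $\Spec L_1$. The field $H^0(\Oc_{Y_2})$ has degree at most $2$ over $L_0$
and embeds in $L_1$. By Lemma~\ref{lem:field}, it is $L_0$. The sequence
\[
0\to\Oc_{Y_1\cup Y_2}\to\Oc_{Y_1}\oplus\Oc_{Y_2}\to L_1\to0
\]
now gives
\[
h^1(\Oc_Y)\ge h^1(\Oc_{Y_1\cup Y_2})\ge\binom{d-3}2+(d-2)-1=\binom{d-2}2 .
\]

It remains to check that $h^0(\Oc_Y)=1$. Let $\tilde Y$ be the special fiber of
a resolution of $\mathcal Y$. On a regular model whose special fiber has
multiplicities with greatest common divisor $1$, the ring
$H^0(\Oc_{\tilde Y})$ is a field; see \cite[Tags 0C68 and 0C69]{Stacks} and the
proof of \cite[Proposition 3.3]{CCJS}. This field embeds in
$H^0(\Oc_{Y_1})=L_0$. Since $\mathcal Y$ is normal, $H^0(\Oc_Y)$ injects into
$H^0(\Oc_{\tilde Y})$. Thus $h^0(\Oc_Y)=1$, and
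$g=h^1(\Oc_Y)\ge\binom{d-2}2$. This excludes case (ii).
\end{proof}

\section{The fibering genus of hypersurfaces without lines}\label{sec:nolines}

For $d\ge2n$ the canonical bundle is positive enough to argue over $\CC$.

\begin{theorem}\label{thm:nolines}
A very general hypersurface $X\subset\PP^{n+1}_\CC$ with $n\ge2$ and
$d\ge\max\{2n,31\}$ satisfies $\fg(X)\ge\binom{d-1}2$.
\end{theorem}

\begin{proof}
Suppose that $X$ has a fibration of degree $m$ and genus $g<\binom{d-1}2$. Let
$C$ be a general fiber on a resolution. Put $\alpha=d-n-2\ge\frac d2-2$. By
adjunction, $\omega_C\otimes H^{-\alpha}$ is effective. Hence
$\alpha m\le2g-2$, which gives $m\le2d+2$. Also $H^1(C,H^\alpha)\ne0$. If
$r=\dim|H|$, Castelnuovo's argument then gives
\begin{equation}\label{eq:r}
m\ge(\alpha+1)(r-1)+2 .
\end{equation}
Indeed, otherwise a general divisor in $|H|$ would impose independent conditions
on $|H^j|$ for all $j>\alpha$, forcing $H^1(C,H^\alpha)=0$. It follows that
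$r\le5$.

Integral plane curves of degree $m$ and geometric genus $g$ depend on at most
$3m+g-1$ parameters \cite[\S3.B]{HM}. A curve in $\PP^N$ is determined by a
birational plane projection together with $n-1$ further sections of $H$. So the
curves with our invariants $m,g,r$ depend on at most
\[
3m+g-1+6(n-1)\le\tfrac12d^2+\tfrac{15}2d
\]
parameters. If the image of $C$ is not planar, then $m\ge d$ by \eqref{eq:r}.
Summing the Hilbert function of a general hyperplane section, we see that the
image imposes at least $\sum_{j=0}^d\min\{d,2j+1\}\ge\frac34d^2$ conditions on
forms of degree $d$. For $d\ge31$ this exceeds the number of parameters. So the
fibration is planar.

The hypersurface $X$ contains no line, so $m\le d$. Put
$\delta=\binom{m-1}2-g$. A plane curve of degree $m$ imposes
$dm+1-\binom{m-1}2$ conditions on forms of degree $d$. Our curves depend on at
most $3(n-1)+3m+g-1$ parameters, and $X$ contains an $(n-1)$-dimensional family
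of them. Comparing these numbers gives
\[
m(d-m)+\delta\le2n-2\le d-2 .
\]
Hence $m=d$ and $1\le\delta\le d-2$.

By Lemma~\ref{lem:order}, we obtain a plane over $\CC(\PP^N)$ through the
generic point of $\PP^N$. It is tangent to $X$ at a closed point of degree at
most $d-2$. The closure of this point is an $N$-dimensional subvariety $\Gamma$
of
\[
I=\{(x,p)\in X\times\PP^N : p\in\mathbb T_xX\},
\]
where $\mathbb T_xX$ is the tangent hyperplane. The degree of $\Gamma$ over
$\PP^N$ lies between $1$ and $d-2$.

On the other hand, $I$ is the bundle of lines in
$\mathcal T=\ker\bigl(\Oc_X^{N+1}\to\Oc_X(d-1)\bigr)$, where the map is given by
the partial derivatives of the equation. For $i\ge1$, the class
$c_i(\mathcal T)$ is divisible by $d-1$. The hyperplane class $\xi$ of the
second factor satisfies $\xi^N=-\sum_{i\ge1}c_i(\mathcal T)\,\xi^{N-i}$ on $I$.
So the degree $\xi^N\cdot\Gamma$ is divisible by $d-1$, a contradiction.
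\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For the upper bounds, project from a line, chosen inside $X$ when $d\le2n-1$.
The lower bound for $d\le2n-1$ follows from Theorem~\ref{thm:X0} and
Lemma~\ref{lem:spec}. For $d\ge2n$ it is Theorem~\ref{thm:nolines}.
\end{proof}

\end{document}
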